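\documentclass[letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Pre}{\mathcal{P}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\mot}{\mathrm{mot}}
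\newcommand{\MZ}{\mathrm{M}\mathbb{Z}}
\newcommand{\Be}{\mathrm{Re}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator*{\colim}{colim}

\title{Cancellation and the Beilinson--Lichtenbaum theorem\\ in Bredon motivic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the cancellation theorem for equivariant motives over a perfect field, with the exponential characteristic inverted, for every finite group of invertible order. In characteristic zero we also prove that homotopy invariant presheaves with equivariant transfers have homotopy invariant cohomology. It follows that Bredon motivic cohomology is representable for every finite group. Over the complex numbers we show that it satisfies the Beilinson--Lichtenbaum comparison with topological Bredon cohomology.

\paragraph{Mathematics Subject Classification 2020.} Primary: 14F42, 55P91. Secondary: 14L30, 19E15.
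\end{abstract}

\tableofcontents

\section{Introduction}

Voevodsky's theory of motives rests on two theorems about presheaves with transfers. The first says that homotopy invariance passes from such a presheaf to its Nisnevich cohomology \cite{V00}. The second, the cancellation theorem \cite{V10}, says that nothing is lost by inverting the Tate motive. Together they make motivic cohomology, defined by explicit complexes of cycles, a representable theory. They also underlie the proof of the Beilinson--Lichtenbaum conjecture \cite{V11}, which ties this theory to topology.

Motivic homotopy theory for actions of a finite group $G$ goes back to Voevodsky's lectures \cite{Del}, and its foundations were developed by Heller--Krishna--{\O}stv{\ae}r \cite{HKO} and Hoyois \cite{Hoy}. Its counterpart of ordinary cohomology is Bredon motivic cohomology, defined for all $G$ by Heller--Voineagu--{\O}stv{\ae}r \cite{HVO1}. They proved homotopy invariance of cohomology when all irreducible representations of $G$ are one-dimensional. They proved cancellation for $G=\Z/2$, by a method confined to groups of exponent two. In \cite{HVO2} they obtained representability and a Beilinson--Lichtenbaum theorem for $\Z/2$. To our knowledge, cancellation has remained open even for $\Z/3$, and homotopy invariance for every nonabelian group.

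In this paper we remove the restrictions on the group. Let $k$ be a perfect field of exponential characteristic $e$ in which $|G|$ is invertible. Write $\DM^{G,\eff}(k)$ for the category of effective equivariant motives with coefficients in $\Z[1/e]$, and $T^V=\P(V\oplus1)/\P(V)$ for the sphere of a representation $V$.

\begin{theorem}[Cancellation]\label{thm:A}
For every representation $V$, the endofunctor $M(T^V)\otimes-$ of $\DM^{G,\eff}(k)$ is fully faithful.
\end{theorem}

\begin{theorem}[Homotopy invariance]\label{thm:B}
Suppose that $k$ has characteristic zero. If $F$ is a homotopy invariant presheaf with equivariant transfers, then the presheaves $H^i_{\Nis}(-,F_{\Nis})$ on smooth $G$-schemes are homotopy invariant.
\end{theorem}

Bredon motivic cohomology $H^i_G(X,\Z(V))$ is the equivariant Nisnevich hypercohomology of the complex
\[
\Z(V)=C_*\Z_{\tr}(T^V)[-2\dim V].
\]
In characteristic zero, the two theorems imply that it is represented by a commutative motivic ring $G$-spectrum $\MZ_G$ (Corollary \ref{cor:rep}). Over $\C$ this spectrum realizes to the Eilenberg--Mac\,Lane spectrum of the constant Mackey functor $\underline{\Z}$, and we obtain the following comparison.

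\begin{theorem}[Equivariant Beilinson--Lichtenbaum]\label{thm:C}
Let $G$ be a finite group, $X$ a smooth quasi-projective complex $G$-variety, $V$ a complex representation of dimension $d$, and $n\geq1$. The realization map to Bredon cohomology
\[
H^i_G(X,\Z/n(V))\longrightarrow H_G^{V+i-2d}(X(\C);\underline{\Z/n})
\]
is bijective for $i\leq d$ and injective for $i=d+1$.
\end{theorem}

For the trivial group this is the theorem of Rost and Voevodsky, which we use as an input. For $G=\Z/2$ it is the range found in \cite{HVO2} for these gradings.

The earlier arguments proceed one coordinate at a time, and an irreducible representation of dimension greater than one has no invariant coordinate. Presentation lemmas offer no general substitute. Bachmann \cite{BacG} proved an equivariant form of Gabber's lemma for $\Z/2$. Belfiori \cite{Bel} extended it to cyclic groups of prime power order and showed that it fails for the other abelian groups. We use two different ingredients.

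The first is the method by which Gepner and Heller \cite{GH} proved the motivic tom Dieck splitting. Filtering by isotropy reduces a question to $G$-schemes whose stabilizers are concentrated at one conjugacy class. For these, an Adams isomorphism identifies fixed points with quotients. We carry this out for motives, using a fixed point functor for each orbit over a function field. Cancellation for the trivial sphere then follows from Voevodsky's theorem over these fields. The passage to all representation spheres uses a theorem of Bachmann \cite{Bac}, itself deduced from the tom Dieck splitting. The splitting enters again, directly, in the proof of Theorem \ref{thm:C}.

The second ingredient is an equivariant Noether normalization, Proposition \ref{prop:noether}. An affine \'etale neighborhood of the origin in a representation $V$ admits a \emph{finite} equivariant map to $V$ which is \'etale at the base point. We construct it as a vector field which is nowhere zero at infinity. Such a field exists because, at each boundary point, the stabilizer fixes more logarithmic tangent directions than the dimension of the boundary stratum. Transfer along this map shows that a homotopy invariant presheaf with transfers is locally zero as soon as it vanishes on orbits. This step uses resolution of singularities, and we do not prove Theorem \ref{thm:B} in positive characteristic.

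\paragraph{Outline:} Section \ref{sec:motives} recalls equivariant motives. Section \ref{sec:fixed} treats fixed point functors, the isotropy filtration and the Adams isomorphism. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{sec:cancel}, \ref{sec:invariance} and \ref{sec:BL}, respectively.

\paragraph{Notation:} We keep $G$, $k$ and $e$ as above and put $\Lambda=\Z[1/e]$. Let $\Sm^G_k$ be the category of smooth quasi-projective $G$-schemes over $k$. The stabilizer $\Stab(x)$ of a point $x$ consists of the elements which fix $x$ and act trivially on $k(x)$. We write $\SH^G(k)$ for the $\infty$-category of motivic $G$-spectra \cite{Hoy}, and $T$ for the sphere of the trivial line and for its motive. For the trivial group we omit $G$ from the notation.

\section{Equivariant motives}\label{sec:motives}

We recall the basic definitions, describe the local structure of smooth $G$-schemes, and record the nonequivariant results that we need.

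\subsection{Presheaves with transfers}

The category $\Cor^G_k$ has the objects of $\Sm^G_k$, and its morphisms are the groups $\Cor_k(X,Y)^G$ of invariant finite correspondences. A \emph{presheaf with equivariant transfers} is an additive presheaf of $\Lambda$-modules on $\Cor^G_k$. Let $\Pre^G(k)$ be the derived $\infty$-category of such presheaves, with the tensor product extending the product of schemes. Write $\Lambda_\tr(X)$ for the presheaf represented by $X$, and $C_*F(X)=F(X\times\Delta^\bullet)$ for the Suslin complex.

We use the following facts about the equivariant Nisnevich topology \cite{HKO}, \cite[\S\S3--4]{HVO1}. Each $X$ has finite cohomological dimension. The henselizations $X^h_O$ of smooth $G$-schemes along orbits $O=Gx$ of points form a conservative family of points. Nisnevich hypercohomology $L_\Nis$ preserves transfers. Hence it is the localization of $\Pre^G(k)$ at the stalkwise equivalences, and its local objects are those which satisfy Nisnevich excision.

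The category $\DM^{G,\eff}(k)\subseteq\Pre^G(k)$ consists of the $\A^1$-invariant objects which satisfy excision. It is closed under colimits, and the inclusion has a symmetric monoidal left adjoint $L_\mot$. The motives $M(X)=L_\mot\Lambda_\tr(X)$ are compact generators. The functor $M$ extends to a symmetric monoidal left adjoint on based motivic $G$-spaces.

\subsection{Orbits}

An \emph{orbit} is a $G$-scheme $O$ which is a disjoint union of spectra of finitely generated field extensions of $k$, permuted transitively by $G$. The ring $K=\OO(O)^G$ is a field, and $O$ is finite \'etale over $K$.

Smooth $G$-schemes over $K$, and correspondences between them, spread out over smooth $k$-varieties with function field $K$. Taking the filtered colimit over these models extends any $F\in\Pre^G(k)$ to $\Cor^G_K$. We denote the extension again by $F$. In particular $F(O)$ is defined.

\begin{definition}
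A smooth $G$-scheme $Y$ is \emph{concentrated} if $y\mapsto\Stab(y)$ is locally constant.
\end{definition}

Equivalently, every fixed locus $Y^H$ is open and closed. Products of concentrated schemes are concentrated, as are $G$-schemes \'etale over them. If $Y$ is concentrated, then $Y/G$ is smooth and $Y\to Y/G$ is finite \'etale. Indeed, the group preserving a component of $Y$ acts on it through a quotient which acts freely.

\begin{lemma}\label{lem:local}
Let $O$ be the orbit of a point of $X\in\Sm^G_k$. There are an equivariant vector bundle $V\to O$ and an equivariant $k$-isomorphism $X^h_O\cong V^h_O$, where $O\subseteq V$ is the zero section. If $X$ is concentrated, then $V\cong O\times_K\A^c_K$ with trivial action on $\A^c_K$.
\end{lemma}

\begin{proof}
Let $R=\OO(X^h_O)$ and let $\mathfrak m$ be the ideal of $O$. Since taking invariants is exact, $R^G$ is a henselian local ring with residue field $K$. Lift a separating transcendence basis $t_1,\dots,t_a$ of $K/k$ to $R^G$. Hensel's lemma extends this to a $k$-embedding $K\to R^G$. The \'etale $K$-algebra $\OO(O)$ then lifts to $R$ uniquely, hence equivariantly.

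By averaging, choose an equivariant $\OO(O)$-linear section of $\mathfrak m\to\mathfrak m/\mathfrak m^2$. It defines a map $X^h_O\to V=\Spec\mathrm{Sym}(\mathfrak m/\mathfrak m^2)$ which is the identity on $O$. The $dt_i$ and the differentials of minimal generators of $\mathfrak m$ form a basis of $\Omega_{R/k}$ on each component. So the map is pro-\'etale and identifies the henselizations.

If $X$ is concentrated, stabilizers act trivially on the fibers of $V$. Then $V$ descends to $K$.
\end{proof}

\subsection{The nonequivariant theorems}

The following is due to Voevodsky for perfect fields \cite{V00,V10} and to Suslin in general \cite{Sus}.

\begin{theorem}\label{thm:classical}
Let $K$ be any field of exponential characteristic $e$, and take coefficients in $\Lambda$.
\begin{enumerate}
\item For $F\in\Pre(K)$, the map $L_\Nis C_*F\to L_\mot F$ is an equivalence.
\item The endofunctor $T\otimes-$ of $\DM^\eff(K)$ is fully faithful.
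\end{enumerate}
\end{theorem}

\section{Fixed point functors}\label{sec:fixed}

In this section we attach a fixed point functor to each orbit. These are the analogues for motives of the functors which Bachmann attaches to gerbes in \cite{Bac}. We show that they are jointly conservative and compute them on generators.

\subsection{Fixed points at an orbit}

\begin{definition}
Let $O$ be an orbit with $O/G=\Spec K$. For $F\in\Pre^G(k)$, define $F^O\in\Pre(K)$ by
\[
F^O(S)=F(O\times_KS),
\]
where $G$ acts trivially on $S$.
\end{definition}

For $O=G/H\times\Spec k$ this is the $H$-fixed point functor.

\begin{lemma}\label{lem:commute}
There is a natural equivalence $(L_\mot F)^O\simeq L_\mot(F^O)$. In particular, $(-)^O$ restricts to a colimit preserving functor $\DM^{G,\eff}(k)\to\DM^\eff(K)$.
\end{lemma}

\begin{proof}
The functor $(-)^O$ preserves colimits and commutes with $C_*$. It preserves $\A^1$-invariance. It preserves excision, because the product of $O$ with a Nisnevich square over $K$ spreads out to an equivariant Nisnevich square over $k$.

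If $S$ is the henselization of a smooth $K$-scheme at a point $s$, then $O\times_KS$ is a henselization along the orbit $O\times_Ks$. Hence $(-)^O$ preserves stalkwise equivalences. Motivic equivalences form the strongly saturated class generated by the stalkwise equivalences and the maps inverted by $C_*$. So $(-)^O$ preserves motivic equivalences as well as local objects.
\end{proof}

\begin{corollary}\label{cor:onorbits}
For every $F\in\Pre^G(k)$ and every orbit $O$, the map $(C_*F)(O)\to(L_\mot F)(O)$ is an equivalence.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:commute} and Theorem \ref{thm:classical}(1) to $F^O$, and evaluate at $\Spec K$.
\end{proof}

\subsection{Filtering by isotropy}

The next argument is the induction over adjacent families from \cite[\S3]{GH}.

\begin{proposition}\label{prop:generate}
The motives of concentrated schemes generate $\DM^{G,\eff}(k)$ as a localizing subcategory.
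\end{proposition}

\begin{proof}
Let $\mathcal L$ be the subcategory that they generate. Let $\FF$ be a family of subgroups, that is, a set closed under conjugation and passage to subgroups. We show by induction on $|\FF|$ that $M(X)\in\mathcal L$ whenever all stabilizers of $X$ lie in $\FF$. If $\FF$ is empty, so is $X$.

Otherwise choose a maximal $H\in\FF$, and let $\FF'$ be $\FF$ with the conjugates of $H$ removed. By maximality, the fixed loci of the distinct conjugates of $H$ are disjoint. Their union $Z\subseteq X$ is smooth, closed and concentrated. Let $N$ be its normal bundle. The stabilizer of a point of $Z$ fixes no nonzero normal vector. So both $X\smallsetminus Z$ and $N\smallsetminus Z$ have stabilizers in $\FF'$, and their motives lie in $\mathcal L$. Also $M(N)\simeq M(Z)\in\mathcal L$. Homotopy purity \cite[Theorem 3.23]{Hoy} gives
\[
M(X)/M(X\smallsetminus Z)\simeq M(N)/M(N\smallsetminus Z),
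\]
and therefore $M(X)\in\mathcal L$.
\end{proof}

\begin{corollary}\label{cor:conservative}
The functors $(-)^O$ are jointly conservative on $\DM^{G,\eff}(k)$.
\end{corollary}

\begin{proof}
Suppose that $E^O\simeq0$ for all $O$. By Lemma \ref{lem:local}, every stalk of $E$ on a concentrated scheme is a stalk of some $E^O$, so it vanishes. Schemes \'etale over a concentrated scheme $Y$ are concentrated, so Nisnevich descent gives $E(Y)\simeq0$. Now apply Proposition \ref{prop:generate}.
\end{proof}

\subsection{The Adams isomorphism for motives}

Let $Y\in\Sm^G_k$ and put $Z=O\times_kY$, a smooth $G$-scheme over $K$. Since $O$ is finite \'etale over $K$, correspondences from $O\times_KS$ to $Y$ are the same as correspondences from $S$ to $Z$. Thus
\begin{equation}\label{eqn:invariants}
\Lambda_\tr(Y)^O(S)=\Cor_K(S,Z)^G\otimes\Lambda.
\end{equation}

\begin{proposition}[Adams isomorphism]\label{prop:adams}
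If $Y$ is concentrated, the transfer along $Z\to Z/G$ induces an equivalence
\[
M\big((O\times_kY)/G\big)\xrightarrow{\ \sim\ }M(Y)^O.
\]
\end{proposition}

\begin{proof}
The scheme $Z$ is concentrated, so $Z\to Z/G$ is finite \'etale. Composition with its transpose is a map of presheaves with transfers $\Cor_K(-,Z/G)\to\Cor_K(-,Z)^G$. It sends an elementary correspondence to its preimage. That preimage is reduced, and its components form a single $G$-orbit. Such orbit sums are a basis of the target, so the map is an isomorphism. Apply \eqref{eqn:invariants} and Lemma \ref{lem:commute}.
\end{proof}

We regard $N\in\DM^\eff(k)$ as an equivariant motive with trivial action. The external product of correspondences defines a natural map $N_K\otimes E^O\to(N\otimes E)^O$.

\begin{corollary}[Projection formula]\label{cor:projection}
This map is an equivalence for all $N\in\DM^\eff(k)$ and $E\in\DM^{G,\eff}(k)$.
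\end{corollary}

\begin{proof}
Both sides preserve colimits in each variable. By Proposition \ref{prop:generate}, we may take $N=M(W)$ and $E=M(Y)$ with $Y$ concentrated. Proposition \ref{prop:adams} identifies the map with the one induced by the isomorphism
\[
W_K\times_K(O\times_kY)/G\cong(O\times_kW\times_kY)/G.\qedhere
\]
\end{proof}

\section{The cancellation theorem}\label{sec:cancel}

We first cancel the trivial sphere and then pass to arbitrary representations.

\begin{proposition}\label{prop:trivial}
The endofunctor $T\otimes-$ of $\DM^{G,\eff}(k)$ is fully faithful.
\end{proposition}

\begin{proof}
Its right adjoint $\Omega_T$ sends $E$ to the presheaf $X\mapsto\mathrm{fib}(E(X\times\P^1)\to E(X))$. So $\Omega_T$ commutes with $(-)^O$. Applying $(-)^O$ to the unit $E\to\Omega_T(T\otimes E)$ gives the composite
\[
E^O\longrightarrow\Omega_T(T\otimes E^O)\longrightarrow\Omega_T\big((T\otimes E)^O\big).
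\]
The first map is an equivalence by Theorem \ref{thm:classical}(2), and the second by Corollary \ref{cor:projection}. By Corollary \ref{cor:conservative}, the unit is an equivalence.
\end{proof}

Consider the category of smooth $G$-schemes and equivariant spans $X\leftarrow Z\to Y$ whose left leg is finite \'etale. Let $\mathrm{Spc}^{G,\mathrm{fet}}(k)$ be the motivic localization of the $\infty$-category of presheaves on it which take finite sums to products.

\begin{theorem}[{Bachmann \cite[Theorem 1.1 and Proposition 1.3]{Bac}}]\label{thm:bachmann}
Every representation sphere is invertible in $\mathrm{Spc}^{G,\mathrm{fet}}(k)[T^{-1}]$, and this category is equivalent to $\SH^G(k)$. Moreover, $\SH^G(k)$ is generated as a localizing subcategory by the objects $T^{-j}\wedge\Sigma^\infty Y_+$, with $Y\in\Sm^G_k$ and $j\in\Z$.
\end{theorem}

Define $\DM^G(k)=\DM^{G,\eff}(k)[T^{-1}]$. The following statement contains Theorem \ref{thm:A}.

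\begin{theorem}\label{thm:cancel}
The functor $\DM^{G,\eff}(k)\to\DM^G(k)$ is fully faithful, and $M(T^V)$ is invertible in $\DM^G(k)$ for every $V$. Consequently $M(T^V)\otimes-$ is fully faithful on $\DM^{G,\eff}(k)$.
\end{theorem}

\begin{proof}
The cyclic permutation of $T^{\otimes3}$ is homotopic to the identity. So $\DM^G(k)$ is the colimit, in presentable $\infty$-categories, of the sequence of functors $T\otimes-$ \cite[Corollary 2.22]{Rob}. These functors preserve compact objects and are fully faithful by Proposition \ref{prop:trivial}. This proves the first assertion.

An equivariant span with finite \'etale left leg determines an invariant finite correspondence, compatibly with composition, sums and products. We therefore obtain a symmetric monoidal left adjoint $\mathrm{Spc}^{G,\mathrm{fet}}(k)\to\DM^{G,\eff}(k)$ which sends $T^V$ to $M(T^V)$. After inverting $T$, Theorem \ref{thm:bachmann} gives the second assertion.

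Finally, $M(T^V)\otimes-$ is the restriction of an autoequivalence of $\DM^G(k)$ to a full subcategory.
\end{proof}

\section{Homotopy invariance}\label{sec:invariance}

From now on $k$ has characteristic zero, so that $\Lambda=\Z$. Corollary \ref{cor:conservative} applies only to objects already known to be motivic. In this section we prove a detection result for presheaves, and deduce Theorem \ref{thm:B}.

\subsection{Equivariant Noether normalization}

\begin{proposition}\label{prop:noether}
Let $O$ be an orbit and $V\to O$ an equivariant vector bundle. Let $\epsilon:U\to V$ be an equivariant \'etale map with $U$ affine, and let $z:O\to U$ be an equivariant lift of the zero section. There is a finite equivariant $O$-morphism $\phi:U\to V$ such that $\phi z$ is the zero section and $\phi$ is \'etale along $z(O)$.
\end{proposition}

\begin{proof}
We work over $K=\OO(O)^G$.

\emph{Step 1: a compactification.} Embed $U$ as a closed subscheme of a representation $W$. Take its closure in $\P(W\oplus1)$, and let $A_0$ be the divisor at infinity. Functorial resolution \cite[Chapter 3]{Kol} gives a smooth projective $G$-scheme $\overline U\supseteq U$ whose boundary $D$ is a normal crossings divisor. It is obtained by blowing up invariant centers lying over $A_0$.

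There is an invariant divisor $E$ supported on $D$ such that $-E$ is relatively ample. Subtracting $E$ from a large multiple of the pullback of $A_0$ gives an invariant ample effective divisor $A$ with support $D$. After replacing $A$ by $|G|A$, the line bundle $\OO(A)$ is the pullback of an ample line bundle $L$ along $q:\overline U\to\overline U/G$.

Since $\overline U$ is normal, the map $U\to O$ extends to $\overline U$. Let $\mathcal V$ be the pullback of $V$ to $\overline U$, and put $\TT=T_{\overline U}(-\log D)$. The differential of $\epsilon$ identifies $\TT|_U$ with $\mathcal V|_U$. Thus invariant sections of $\TT|_U$ are the same as equivariant $O$-morphisms $U\to V$. For large $m$, the identification extends to a map
\[
\iota:\mathcal V\longrightarrow\TT(mA)
\]
which vanishes along $D$.

\emph{Step 2: a dimension count.} Work over an algebraic closure $\overline K$. For $r\geq1$, let $D_r$ be the smooth locus where $D$ has exactly $r$ branches. Let $y\in D_r$ be a closed point with stabilizer $H$, and let $x_1,\dots,x_r$ be local equations for the branches. There is an $H$-equivariant exact sequence
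\[
0\longrightarrow\bigoplus_{i=1}^r\overline K\cdot x_i\partial_{x_i}\longrightarrow\TT_y\longrightarrow T_yD_r\longrightarrow0.
\]
The displayed basis of the kernel is dual to the residues along the branches. So $H$ permutes it and fixes its sum. Since $D_r^H$ is smooth with tangent space $(T_yD_r)^H$, we get
\begin{equation}\label{eqn:count}
\dim\TT_y^H\geq1+\dim_yD_r^H.
\end{equation}
The same holds for $\TT(mA)$, because $H$ acts trivially on the fiber of $\OO(A)$.

\emph{Step 3: a general section.} Let $\mathcal I$ be the ideal of $z(O)$. Let $\Sigma$ be the space of invariant sections of $\TT(mA)$ which agree with $\epsilon$ modulo $\mathcal I^2$. For large $m$ it is nonempty by Serre vanishing. It is then an affine space under the global sections of
\[
q_*(\mathcal I^2\TT)^G\otimes L^m.
\]
Increasing $m$, we may assume that this sheaf is globally generated. As taking invariants is exact, the evaluation map $\Sigma_{\overline K}\to\TT(mA)_y^H$ is then surjective for every $y$ as in Step 2.

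Let $C$ be a component of the locus of points of $D_r$ with stabilizer exactly $H$. There are finitely many such $C$, and they cover $D$. By \eqref{eqn:count}, the set
\[
\{(y,s)\in C\times\Sigma_{\overline K}\mid s(y)=0\}
\]
has dimension less than $\dim\Sigma$. Since $K$ is infinite, there is $s\in\Sigma(K)$ with no zero on $D$.

\emph{Step 4: finiteness.} Let $\phi:U\to V$ correspond to $s|_U$. It agrees with $\epsilon$ to first order along $z(O)$, so it vanishes and is \'etale there. Consider the closed subscheme
\[
\Gamma=\{(y,v)\in\overline U\times_OV\mid s(y)=\iota_y(v)\}.
\]
It has no point over $D$, where $\iota$ vanishes and $s$ does not. Over $U$ it is the graph of $\phi$. Hence $\phi$ is identified with the projection $\Gamma\to V$, which is proper. A proper affine morphism is finite.
\end{proof}

\subsection{Detection on orbits}

The use of a transfer to cancel a germ against points where it is already known to vanish goes back to Voevodsky \cite{V00}, who works with relative curves. Proposition \ref{prop:noether} lets us treat all directions at once.

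\begin{proposition}\label{prop:detect}
Let $F$ be a homotopy invariant presheaf with equivariant transfers. If $F(O)=0$ for every orbit $O$, then $F_\Nis=0$.
\end{proposition}

\begin{proof}
We show that $F(X^h_O)=0$ for all $X$ and $O\subseteq X$, by induction on $c=\dim X^h_O$. By Lemma \ref{lem:local}, we may replace $X^h_O$ by $V^h_O$, for a bundle $V\to O$ of rank $c$. An element of $F(V^h_O)$ is represented by some $\alpha\in F(U)$, with $U\to V$ and $z:O\to U$ as in Proposition \ref{prop:noether}.

Call an orbit $P\subseteq U$ \emph{good} if $\alpha$ restricts to zero on $U^h_P$. We must show that $z(O)$ is good. Orbits of nonclosed points are good by induction.

If $P$ is good, then $\alpha$ vanishes on an equivariant \'etale $U$-scheme which has an equivariant section over $P$. This section extends over a dense invariant open subset of the closure of $P$, and every orbit in that subset is good. By noetherian induction, only finitely many orbits are not good, and they are closed. After inverting an invariant function on $U$, we may assume that every orbit other than $z(O)$ is good.

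Choose $\phi:U\to V$ as in Proposition \ref{prop:noether}. It is a finite map between smooth schemes of the same pure dimension. So the transpose of its graph is an invariant finite correspondence, and we obtain $\phi_*\alpha\in F(V)$. Scaling is an equivariant $\A^1$-contraction of $V$ onto $O$, so $F(V)\cong F(O)=0$. Thus $\phi_*\alpha=0$.

The base change of $\phi$ to $V^h_O$ is finite over a henselian scheme. It is therefore the disjoint union of the schemes $U^h_P$, as $P$ runs through the orbits in $\phi^{-1}(O)$. The summand for $P=z(O)$ maps isomorphically to $V^h_O$, and $\alpha$ vanishes on the other summands. Passing to a finite stage, we find an equivariant \'etale neighborhood $W\to V$ of $O$ and a decomposition
\[
U\times_VW=W'\amalg R.
\]
Here $W'$ is an \'etale neighborhood of $z(O)$ in $U$, the map $W'\to W$ is an isomorphism, and $\alpha|_R=0$. Transfers commute with \'etale base change. Writing $\psi:R\to W$ for the projection and identifying $W'$ with $W$, we get
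\[
0=(\phi_*\alpha)|_W=\alpha|_{W'}+\psi_*(\alpha|_R)=\alpha|_{W'}.
\]
Hence $z(O)$ is good.
\end{proof}

\begin{theorem}\label{thm:invariance}
For every $F\in\Pre^G(k)$, the map $L_\Nis C_*F\to L_\mot F$ is an equivalence.
\end{theorem}

\begin{proof}
The cofiber of $C_*F\to L_\mot F$ is $\A^1$-invariant. Its cohomology presheaves are therefore homotopy invariant presheaves with equivariant transfers. They vanish on orbits by Corollary \ref{cor:onorbits}, so their sheafifications vanish by Proposition \ref{prop:detect}.
\end{proof}

If $F$ is a homotopy invariant presheaf, then $F\simeq C_*F$, and the theorem says that $L_\Nis F$ is $\A^1$-invariant. This proves Theorem \ref{thm:B}.

\subsection{Applications}

We first record a standard consequence of resolution of singularities.

\begin{lemma}\label{lem:dual}
For $X\in\Sm^G_k$, the spectrum $\Sigma^\infty X_+$ is dualizable in $\SH^G(k)$.
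\end{lemma}

\begin{proof}
Write $X=\overline X\smallsetminus D$, with $\overline X$ a smooth projective $G$-scheme and $D$ a normal crossings divisor. We show by induction on dimension that the Thom spectrum of $\xi|_X$ is dualizable for every equivariant vector bundle $\xi$ on $\overline X$. The Thom spectrum of $\xi$ itself is dualizable by Atiyah duality \cite[\S6]{Hoy}.

Filter $\overline X$ by the number of branches of $D$. By purity, the cofiber of $\mathrm{Th}(\xi|_X)\to\mathrm{Th}(\xi)$ is built from Thom spectra over the strata $D_r$. The normalization of the closure of $D_r$ is smooth and projective, with normal crossings boundary. Both $\xi$ and the normal bundle extend to it. So the inductive hypothesis applies.
\end{proof}

By Theorem \ref{thm:cancel} and the universal property of $\SH^G(k)$, the functor $M$ extends to a symmetric monoidal left adjoint $\gamma^*:\SH^G(k)\to\DM^G(k)$. Let $\gamma_*$ be its right adjoint. The image of the unit under $\gamma_*$ is a commutative ring spectrum, which we denote by $\MZ_G$.

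\begin{corollary}\label{cor:rep}
Let $X\in\Sm^G_k$, and let $V$ and $W$ be representations of dimensions $d$ and $w$. There are natural isomorphisms
\[
H^i_G(X,\Z(V))\cong[\Sigma^\infty X_+,\ \Sigma^{i-2d}T^V\wedge\MZ_G]\cong\widetilde H^{i+2w}_G(X_+\wedge T^W,\Z(V\oplus W)),
\]
and likewise with coefficients in $\Z/n$. Moreover, $\DM^G(k)$ is equivalent to the category of $\MZ_G$-modules in $\SH^G(k)$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:invariance}, the outer groups are groups of morphisms in $\DM^{G,\eff}(k)$. By Theorem \ref{thm:cancel}, they may be computed in $\DM^G(k)$, where representation spheres are invertible. The isomorphisms follow by adjunction.

The functor $\gamma^*$ takes compact generators to compact generators, so $\gamma_*$ is conservative and preserves colimits. The projection formula holds because $\SH^G(k)$ is generated by dualizable objects, by Lemma \ref{lem:dual}. The last assertion now follows from \cite[Proposition 5.29]{MNN}.
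\end{proof}

\section{The Beilinson--Lichtenbaum theorem}\label{sec:BL}

In this section $k=\C$. A primitive $n$th root of unity defines a map $\tau:\Z/n\to\Z/n(1)$ in $\DM^\eff(\C)$. We first find the range in which multiplication by $\tau$ is bijective. We then identify the result of inverting $\tau$ with Bredon cohomology.

\subsection{Multiplication by $\tau$}

Let $C\tau$ be the cofiber of $\tau$, and let $K$ be a finitely generated extension of $\C$. Say that $N\in\DM^\eff(K)$ has \emph{level} $d$ if
\[
H^i(\Spec K,N\otimes C\tau)=0\qquad\text{for all }i\leq-d.
\]
Objects of level $d$ are closed under extensions, and level $d-1$ implies level $d$. The cofiber of a map from an object of level $d-1$ to an object of level $d$ has level $d$.

\begin{lemma}\label{lem:level}
If $Q$ is a projective $K$-scheme of dimension at most $d$, possibly singular, then $M(Q)$ has level $d$.
\end{lemma}

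\begin{proof}
Suppose first that $Q$ is smooth of pure dimension $d$. By duality, the group in question is $H^{i+2d}(Q,C\tau(d))$. The Rost--Voevodsky theorem \cite{V11} identifies $\Z/n(d)$ with the truncation in degrees at most $d$ of the derived direct image of $\mu_n^{\otimes d}$ from the \'etale topology. So $C\tau(d)$ is a sheaf placed in degree $d+1$, and the group vanishes when $i+2d\leq d$.

In general we may assume that $Q$ is reduced, and we argue by induction on $d$. Choose a resolution $\widetilde Q\to Q$ which is an isomorphism outside a closed subscheme $Q'$ such that $Q'$ and its preimage $E$ have dimension less than $d$. The triangle
\[
M(E)\to M(\widetilde Q)\oplus M(Q')\to M(Q)
\]
of \cite[Theorem 13.26]{MVW} gives the result.
\end{proof}

\begin{lemma}\label{lem:levelO}
Let $Y$ be a connected smooth projective complex $G$-variety of dimension $d$. Then $M(Y)^O$ has level $d$ for every orbit $O$.
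\end{lemma}

\begin{proof}
We filter \eqref{eqn:invariants} by isotropy. Put $Z=O\times_\C Y$. Let $Z_h\subseteq Z$ be the closed set of points whose stabilizer has order at least $h$, and let $Q_h$ be its image in $Z/G$. Let $F_h(S)\subseteq\Cor_K(S,Z)^G$ consist of the cycles supported on $S\times Z_h$. These groups form a finite filtration by subpresheaves with transfers.

The group $(F_h/F_{h+1})(S)$ is free on the sums over $G$-orbits of elementary correspondences whose generic points have stabilizer of order $h$. These orbits correspond bijectively to the elementary correspondences which form a basis of
\[
\big(\Z_\tr(Q_h)/\Z_\tr(Q_{h+1})\big)(S).
\]
Pushforward along $Z\to Z/G$ is $|G|/h$ times this bijection. Pushforward commutes with transfers and both presheaves are torsion free, so the bijection commutes with transfers too. Hence $M(Y)^O$ is a finite extension of the motives $M(Q_h)/M(Q_{h+1})$.

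The group $G$ permutes the components of $Z$ transitively, so their generic stabilizers have a common order $h_0$. Only the indices $h\geq h_0$ contribute, and for these $\dim Q_h\leq d$ and $\dim Q_{h+1}\leq d-1$. By Lemma \ref{lem:level}, each graded piece has level $d$.
\end{proof}

\begin{proposition}\label{prop:tau}
Let $X\in\Sm^G_\C$, and let $V$ be a representation of dimension $d$. The map
\[
\tau:H^i_G(X,\Z/n(V))\longrightarrow H^i_G(X,\Z/n(V\oplus1))
\]
is bijective for $i\leq d$ and injective for $i=d+1$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:invariance}, it suffices to show that $E=M(T^V)\otimes C\tau$ satisfies $H^i(E(X))=0$ for $i\leq-d$.

Lemma \ref{lem:levelO}, applied to $\P(V\oplus1)$ and $\P(V)$, shows that $M(T^V)^O$ has level $d$. By Corollary \ref{cor:projection}, we have $E^O\simeq M(T^V)^O\otimes C\tau$. So the cohomology presheaves of $E$ in degrees at most $-d$ vanish on orbits. By Proposition \ref{prop:detect}, their sheafifications vanish. The claim follows by Nisnevich descent.
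\end{proof}

\subsection{Realization and fixed points}

Taking complex points sends equivariant Nisnevich squares to homotopy pushouts of $G$-spaces, as one checks on fixed loci. It sends $T^V$ to the representation sphere $S^V$. It therefore induces a symmetric monoidal left adjoint $\Be$ from $\SH^G(\C)$ to genuine $G$-spectra. In both categories we write $(-)^G$ for the right adjoint of the trivial action functor. Since $\Be$ commutes with the latter, there is an exchange map $\Be(E^G)\to\Be(E)^G$.

\begin{proposition}\label{prop:realize}
The exchange map is an equivalence for every $E\in\SH^G(\C)$.
\end{proposition}

\begin{proof}
Both sides preserve colimits and commute with smashing by powers of $T$. By Theorem \ref{thm:bachmann}, we may take $E=\Sigma^\infty Y_+$.

For $H\leq G$, write $N$ for its normalizer and $W=N/H$. Let $U_m$ be the open subscheme of the sum of $m$ regular representations of $W$ on which the action is free, and put $P_{H,m}=Y^H\times U_m$. The motivic tom Dieck splitting \cite[Theorem 1.1]{GH} is an equivalence
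\[
\Theta:\bigoplus_{(H)}\ \colim_m\ \Sigma^\infty(P_{H,m}/W)_+\xrightarrow{\ \sim\ }(\Sigma^\infty Y_+)^G,
\]
where the sum runs over conjugacy classes of subgroups.

Its component at $H$ is built from the Adams transformation for $W$ and the Wirthm\"uller isomorphism for $N\leq G$. On a free $W$-scheme, the first is adjoint to the transfer along the quotient map. The second supplies the transfer along $G/N\to\ast$. So the restriction of $\Theta$ to $P_{H,m}/W$ is adjoint to the composite
\[
\Sigma^\infty(P_{H,m}/W)_+\longrightarrow\Sigma^\infty(G\times_NP_{H,m})_+\longrightarrow\Sigma^\infty Y_+.
\]
Here the first map is the transfer along the finite \'etale $G$-map $G\times_NP_{H,m}\to P_{H,m}/W$, and the second is induced by the projection $P_{H,m}\to Y$.

The classical splitting \cite{tD}, \cite[V.11]{LMS} has the same description. The spaces $U_m(\C)$ are free and increasingly connected, so their colimit is a model for $EW$. Finite \'etale transfers are Pontryagin--Thom collapse maps, so they realize to the transfers of finite coverings. Thus, on homotopy groups, $\Be(\Theta)$ followed by the exchange map is the classical splitting. Both splittings are equivalences, and hence so is the exchange map.
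\end{proof}

\begin{corollary}\label{cor:EM}
There is an equivalence $\Be(\MZ_G)\simeq H\underline\Z$.
\end{corollary}

\begin{proof}
Proposition \ref{prop:adams} and Corollary \ref{cor:projection} give $\Z(j)^{G/H}\simeq\Z(j)$ for all $j\geq0$ and $H\leq G$. By Theorem \ref{thm:cancel}, the natural map $\MZ\to F(G/H_+,\MZ_G)^G$ is therefore an equivalence.

The realization of $\MZ$ is $H\Z$ \cite[\S5]{Lev}, and $G/H_+$ is dualizable. So Proposition \ref{prop:realize} gives equivalences $\Be(\MZ_G)^H\simeq H\Z$, compatible with restrictions and conjugations. The double coset formula then determines the transfers, and $\Be(\MZ_G)$ is the Eilenberg--Mac\,Lane spectrum of $\underline\Z$.
\end{proof}

\subsection{The comparison}

Corollaries \ref{cor:rep} and \ref{cor:EM} define the realization map of Theorem \ref{thm:C}. It is compatible with $\tau$, which realizes to an equivalence.

\begin{proof}[Proof of Theorem \ref{thm:C}]
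Apply Proposition \ref{prop:tau} to each representation $V\oplus1^j$. It shows that
\[
H^i_G(X,\Z/n(V))\longrightarrow\colim_jH^i_G(X,\Z/n(V\oplus1^j))
\]
is bijective for $i\leq d$ and injective for $i=d+1$. It remains to identify the colimit with Bredon cohomology.

For any $\MZ$-module $N$ in $\SH(\C)$, realization gives an isomorphism
\begin{equation}\label{eqn:bott}
\colim_j\ H^i\big(\Spec\C,\ N\otimes_{\MZ}\Z/n(j)\big)\xrightarrow{\ \sim\ }\pi_{-i}\big(\Be(N)/n\big).
\end{equation}
Indeed, both sides are homology theories in $N$ which preserve sums. So it suffices to consider Tate twists of duals of motives of smooth varieties. For these, \eqref{eqn:bott} is the nonequivariant Beilinson--Lichtenbaum theorem \cite{V11}, together with the comparison of \'etale and singular cohomology.

Now take
\[
N=F\big(\Sigma^\infty X_+,\ \Sigma^{-2d}T^V\wedge\MZ_G\big)^G,
\]
which is an $\MZ$-module through the map $\MZ\to(\MZ_G)^G$. By Corollary \ref{cor:rep}, the left side of \eqref{eqn:bott} is the colimit above. By Lemma \ref{lem:dual}, Proposition \ref{prop:realize} and Corollary \ref{cor:EM},
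\[
\Be(N)\simeq F\big(\Sigma^\infty X(\C)_+,\ \Sigma^{-2d}S^V\wedge H\underline\Z\big)^G.
\]
So the right side of \eqref{eqn:bott} is $H_G^{V+i-2d}(X(\C);\underline{\Z/n})$.
\end{proof}

\end{document}
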